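\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\ot}{\otimes}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KM}{\mathbb{K}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Fiberwise detection of $KK$-equivalence]{The spaces over which $KK$-equivalence is detected fiberwise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the compact metrizable spaces $X$ with the following property: an element of $KK_X(A,B)$, where $A$ and $B$ are separable nuclear continuous $C(X)$-algebras, is invertible whenever all its fibers are. The characterization is a vanishing condition for products of Bott classes. It is satisfied by all $C$-spaces, in particular by all countable dimensional spaces, and by all spaces of integral cohomological dimension at most two. It fails for a space of cohomological dimension three, and for a weakly infinite dimensional space constructed here. Over the spaces which satisfy it, the fiberwise criterion also holds in $E$-theory for arbitrary separable $C(X)$-algebras, and the UCT passes from the fibers of a nuclear $C(X)$-algebra to the algebra.
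\end{abstract}

\maketitle

\section{Introduction}

Continuous fields of Kirchberg algebras over a compact metrizable space $X$ are classified, after tensoring with $\OO_\infty\ot\cK$, by Kasparov's parametrized groups $KK_X(A,B)$ \cite{Kas,Kir,Gabe}. These groups are hard to compute, so one would like to recognize their invertible elements one fiber at a time. Dadarlat \cite[Thm.~1.1]{Dad} proved that this is possible when $X$ has finite covering dimension. He also showed that it is impossible over the Hilbert cube, which carries fields with fiber $\OO_2$ and nonzero K-theory. Dadarlat and Meyer \cite{DM} gave a criterion which is valid over every space, but which involves the ideals $A(U)$, $U\subset X$ open, in place of the fibers. Recently Bunke \cite{Bun} identified an $\infty$-categorical version of $E$-theory over $X$ with a category of sheaves. He deduced that fibers detect equivalences in it whenever the $\infty$-topos of sheaves on $X$ is hypercomplete.

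We determine exactly when the fiberwise criterion holds. Call a closed set $Y\subset X\times S^2$ \emph{thin} if it contains no sphere $\{x\}\times S^2$. Given thin sets $Y_1,Y_2,\dots$, put
\[
Y^{(n)}=\{(x,z_1,\dots,z_n)\in X\times (S^2)^n : (x,z_k)\in Y_k \text{ for } k\le n\},
\]
and let $b_k$ be the pullback of the Bott class $b\in\widetilde K^0(S^2)$ by the coordinate $z_k$. We say that $X$ has \emph{property} (K) if for every sequence of thin sets there is $n$ such that $b_1b_2\cdots b_n=0$ in $K^0(Y^{(n)})$.

\begin{theorem}\label{thm:main}
For a compact metrizable space $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] For all separable nuclear continuous $C(X)$-algebras $A$ and $B$, an element $\sigma\in KK_X(A,B)$ is invertible if and only if $\sigma_x\in KK(A(x),B(x))$ is invertible for every $x\in X$.
\item[(ii)] For all separable $C(X)$-algebras $A$ and $B$, an element $\sigma\in E_X(A,B)$ is invertible if and only if $\sigma_x\in E(A(x),B(x))$ is invertible for every $x\in X$.
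\item[(iii)] Every separable unital continuous $C(X)$-algebra $A$ with all fibers isomorphic to $\OO_2$ satisfies $A\ot\OO_\infty\cong C(X)\ot\OO_2$.
\item[(iv)] $X$ has property {\rm (K)}.
\end{enumerate}
\end{theorem}

Next we compare (K) with the usual notions of dimension theory. A space $X$ is a \emph{$C$-space} if for every sequence of open covers $\mathcal U_k$ there are families $\mathcal V_k$ of pairwise disjoint open sets such that $\mathcal V_k$ refines $\mathcal U_k$ and $\bigcup_k\mathcal V_k$ covers $X$. It is \emph{weakly infinite dimensional} if for every sequence of pairs of disjoint closed sets there are partitions between these pairs whose intersection is empty. A countable union of finite dimensional metrizable subspaces is a $C$-space, and $C$-spaces are weakly infinite dimensional \cite{AG}. We write $\dim_\ZZ$ for the integral cohomological dimension.

\begin{theorem}\label{thm:positive}
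A compact metrizable space $X$ has property {\rm (K)} if {\rm (a)} $X$ is a $C$-space, or {\rm (b)} $\dim_\ZZ X\le 2$.
\end{theorem}

Part (b) applies to the infinite dimensional compacta of Dydak and Walsh \cite{DW}. These are neither $C$-spaces nor hypercomplete (Remark~\ref{rem:DW}), so neither of those conditions is necessary for the fiberwise criterion. The natural extensions of both parts of Theorem~\ref{thm:positive} are false.

\begin{theorem}\label{thm:negative}
Property {\rm (K)} fails {\rm (a)} for a compact metrizable space with $\dim_\ZZ X=3$, and {\rm (b)} for a weakly infinite dimensional compact metrizable space. Each of these spaces carries a separable unital continuous field $A$ with fibers $\OO_2$ and $K_0(A)\ne0$.
\end{theorem}

The space in (a) is Dranishnikov's \cite{Dra}. The space in (b) is constructed in Section~\ref{sec:wid}. By Theorem~\ref{thm:positive} it is a weakly infinite dimensional compactum which is not a $C$-space. The existence of such a compactum is an old question (see \cite{AG,Fed}); P.~Borst announced an example in a 2005 preprint, which we have not seen and do not use. We do not know whether (K) implies weak infinite dimensionality.

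Combined with Kirchberg's theorem (see Section~\ref{sec:bundles}), Theorem~\ref{thm:main} shows that over a space with property (K), a fiberwise invertible $KK_X$-class between separable stable $\OO_\infty$-stable continuous fields of Kirchberg algebras lifts to an isomorphism. The last section extends the permanence result \cite[Thm.~1.4]{Dad} for the Universal Coefficient Theorem (UCT) to these spaces.

\begin{theorem}\label{thm:uct}
Let $X$ be a compact metrizable space with property {\rm (K)}. A separable nuclear $C(X)$-algebra, continuous or not, satisfies the UCT if all its fibers do.
\end{theorem}

\section{$C(X)$-algebras and $E_X$-equivalence}\label{sec:E}

From now on $X$ is compact and metrizable and all C*-algebras are separable. If $a$ is an element of a $C(X)$-algebra $A$, then $x\mapsto\|a(x)\|$ is upper semicontinuous and has maximum $\|a\|$. For $U\subset X$ open we put $A(U)=C_0(U)A$. We use the following facts on $E$-theory over $X$.
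\begin{enumerate}
\item[(E1)] $E_X$ is a triangulated category with countable direct sums. The functors $A\mapsto A(x)$ and $A\mapsto A(U)$ induce exact functors $E_X\to E$ which preserve these sums \cite[Sec.~2]{DM}.
\item[(E2)] An element of $E_X(A,B)$ is invertible if and only if its image in $E(A(U),B(U))$ is invertible for each open set $U$ \cite[Thm.~3.10]{DM}.
\item[(E3)] If $A$ is nuclear and continuous, then the natural map $KK_X(A,B)\to E_X(A,B)$ is bijective \cite{PT,DM}.
\end{enumerate}
We call $A$ \emph{$E$-contractible} if $E(A,A)=0$. Our first task is to test this property on objects which can be lifted from a fiber to a neighborhood. We use the open relations of Blackadar's shape theory \cite{BlaS}. Lemma~\ref{lem:detect} is a concrete form of an idea of Bunke and D\"unzinger \cite{BD}.

A \emph{system} $R$ consists of a finite set of $*$-polynomials $p$ without constant term in $r$ noncommuting variables, which includes the variables themselves, together with numbers $c_p>0$. Put
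\[
R(A)=\{a\in A^r:\|p(a)\|<c_p\text{ for all }p\}.
\]
This is an open subset of $A^r$ which contains $0$, and it is functorial in $A$. Let $C^*(R)$ be the universal C*-algebra on $r$ generators subject to $\|p\|\le c_p$. A point $a\in R(A)$ defines a $*$-homomorphism $\varphi_a:C^*(R)\to A$, and a path in $R(A)$ defines a homotopy. We need three observations.

(R1) \emph{If $\varphi:A\to B$ is null-homotopic as an asymptotic morphism, then $\varphi(a)$ is connected to $0$ in $R(B)$ for all $a\in R(A)$.} Let $\Phi_t:A\to C([0,1],B)$ be the homotopy. Since $\limsup_t\|p(\Phi_t(a))\|\le\|p(a)\|$, the tuple $\Phi_t(a)$ is a path in $R(B)$ for large $t$. Its endpoints tend to $\varphi(a)$ and $0$, and $R(B)$ is open.

(R2) \emph{The map $\varinjlim\pi_0R(A_n)\to\pi_0R(\varinjlim A_n)$ is bijective for every inductive sequence.} Points and paths in the open set $R(\varinjlim A_n)$ can be approximated by points and polygonal paths which come from some $A_n$. By compactness of $[0,1]$, the strict inequalities then hold along the whole path in some $A_m$.

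(R3) \emph{Every $A$ is an inductive limit $\varinjlim C^*(R_n)$, where the maps $C^*(R_n)\to C^*(R_{n+1})$ and $C^*(R_n)\to A$ are given by points of $R_n(C^*(R_{n+1}))$ and $R_n(A)$.} Let $a=(a_1,a_2,\dots)$ generate $A$. Write the set of polynomials without constant term and with coefficients in $\mathbb Q[i]$ as an increasing union of finite sets, the $n$-th of which involves only the first $n$ variables and contains them. Let $R_n$ be the $n$-th set with the bounds $c_p=\|p(a)\|+1/n$. The resulting map $\varinjlim C^*(R_n)\to A$ is isometric on these polynomials, so it is an isomorphism.

\begin{lemma}\label{lem:detect}
Suppose that $[\varphi_a]=0$ in $E(C^*(R),A)$ for every system $R$ and every $a\in R(A)$. Then $A$ is $E$-contractible.
\end{lemma}
\begin{proof}
Write $A=\varinjlim A_n$ as in (R3) and put $D=SA\ot\cK=\varinjlim SA_n\ot\cK$. By hypothesis and the definition of $E$-theory, each map $SA_n\ot\cK\to D$ is null-homotopic as an asymptotic morphism. By (R2) and (R1), $R(D)$ is connected for every $R$. Now write $D=\varinjlim C^*(R_n)$ as in (R3). By (R2), for each $n$ the map $C^*(R_n)\to C^*(R_m)$ is null-homotopic for large $m$. Hence both outer terms vanish in the Milnor sequence \cite[Ch.~7]{GHT}
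\[
0\to\varprojlim{}^1E_1(C^*(R_n),D)\to E(D,D)\to\varprojlim E(C^*(R_n),D)\to0 .\qedhere
\]
\end{proof}

If $A$ is a $C(X)$-algebra, then $C(S^2,A)$ is a $C(X\times S^2)$-algebra. For $G\subset X\times S^2$ open, let $A_G$ be the ideal $C_0(G)C(S^2,A)$. Regarded as a $C(X)$-algebra, it has the fibers $C_0(G_x)\ot A(x)$.

\begin{lemma}\label{lem:move}
Let $A$ be a $C(X)$-algebra such that $R(A(x))$ is connected for all $x$, and let $a\in R(A)$. There is an open set $G\subset X\times S^2$ with thin closure such that the constant function $a$ is connected in $R(C(S^2,A))$ to a point of $R(A_G)$.
\end{lemma}
\begin{proof}
For $x\in X$, join $a(x)$ to $0$ by a polygonal path in $R(A(x))$, and lift it to a polygonal path $\gamma$ in $A^r$ from $a$ to $0$. By upper semicontinuity, $\gamma(t)(y)\in R(A(y))$ for all $t$ and all $y$ near $x$. So there are finitely many polygonal paths $\gamma_i$ from $a$ to $0$, open sets $V_i$ over which they satisfy the inequalities, and closed sets $F_i\subset V_i$ whose interiors cover $X$.

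Choose pairwise disjoint open discs $D_i\subset S^2$ and closed discs $D_i'\subset D_i$. Choose continuous functions $\phi_i:X\times S^2\to[0,1]$ equal to $1$ on $F_i\times D_i'$ and to $0$ outside $V_i\times D_i$. Write $\gamma_i(t)=a+\sum_jh_{ij}(t)v_{ij}$, a finite sum with $v_{ij}\in A^r$ and continuous scalar functions $h_{ij}$ which vanish at $0$. Put
\[
a_s=a+\sum_{i,j}h_{ij}(s\phi_i)v_{ij}\in C(S^2,A)^r,\qquad 0\le s\le1.
\]
The value of $a_s$ at $(x,z)$ is $\gamma_i(s\phi_i(x,z))(x)$ if $(x,z)\in V_i\times D_i$, and is $a(x)$ otherwise. Thus $a_s$ is a path in $R(C(S^2,A))$ which starts at $a$. Its endpoint vanishes on $\bigcup_iF_i\times D_i'$, and we let $G$ be the complement of this set.
\end{proof}

\begin{proposition}\label{prop:contractible}
If $X$ has property {\rm (K)}, then every $C(X)$-algebra $A$ with $E$-contractible fibers is $E$-contractible.
\end{proposition}
\begin{proof}
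After replacing $A$ by $SA\ot\cK$, we may assume that the identity of each $A(x)$ is null-homotopic as an asymptotic morphism. The same is then true for the tensor product of $A(x)$ with any commutative C*-algebra.

Fix $R$ and $a\in R(A)$. By (R1) we can apply Lemma~\ref{lem:move} successively to $A_0=A$, $A_1=(A_0)_{G_1}$, $A_2=(A_1)_{G_2}$, and so on. We obtain thin sets $Y_k=\overline{G_k}$, ideals $A_n\subset C((S^2)^n,A)$, and points $a_n\in R(A_n)$ which are connected to the constant function $a$ in $R(C((S^2)^n,A))$. The action of $C(X\times(S^2)^n)$ on $A_n$ factors through $C(Y^{(n)})$. Choose $n$ such that $\beta=b_1\cdots b_n\in K^0(X\times(S^2)^n)$ vanishes on $Y^{(n)}$.

For a $C(X\times(S^2)^n)$-algebra $B$, let $\beta_B\in E(B,B)$ be $\beta\ot\id_B$ followed by the multiplication map $C(X\times(S^2)^n)\ot B\to B$. This element is natural in $B$, and $\beta_{A_n}=0$. Take $B=C((S^2)^n,A)$. The map $1\ot\varphi_a:C^*(R)\to B$ is homotopic to $\varphi_{a_n}$, which takes values in $A_n$. Therefore
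\[
(b\times\dots\times b)\ot[\varphi_a]=\beta_B\circ[1\ot\varphi_a]=0.
\]
By Bott periodicity, $b\times\dots\times b\in E(\CC,C((S^2)^n))$ has a left inverse. So $[\varphi_a]=0$, and Lemma~\ref{lem:detect} applies.
\end{proof}

\section{$\OO_2$-bundles and products in K-theory}\label{sec:bundles}

The following construction is modeled on the infinite tensor products of \cite{HRW} and \cite[Sec.~3]{Dad}.

\begin{proposition}\label{prop:bundle}
Let $Y\to X$ be an open continuous surjection of compact metrizable spaces. Suppose that the classes $\xi_1,\xi_2,\ldots\in K^0(Y)$ vanish on every fiber $Y_x$ and that $\xi_1\cdots\xi_n\neq0$ for all $n$. Then there is a unital continuous $C(X)$-algebra with all fibers isomorphic to $\OO_2$ and with nonzero $K_0$-group.
\end{proposition}
\begin{proof}
Represent $\xi_n\in K^0(Y)\cong K_0(C(Y,\OO_\infty))$ by a full projection $q_n\in C(Y,\OO_\infty)$ \cite{Cun}. Let $A_n$ be the full corner of $C(Y,\OO_\infty^{\ot n})$ defined by $q_1\ot\dots\ot q_n$. It is a continuous $C(X)$-algebra because $Y\to X$ is open. The maps $A_n\to A_{n+1}$, $a\mapsto a\ot q_{n+1}$, are unital and fiberwise injective. So $A=\varinjlim A_n$ is a nuclear continuous $C(X)$-algebra.

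Identify $K_*(A_n)$ with $K^*(Y)$. The connecting map is then multiplication by $\xi_{n+1}$, and $[1_{A_n}]=\xi_1\cdots\xi_n$. Hence $[1_A]\ne0$. The same computation over $Y_x$ gives $K_*(A(x))=0$. Since $A(x)$ belongs to the bootstrap class, it is $KK$-contractible.

By \cite[Thm.~2.5]{Dad}, which does not restrict $\dim X$, the algebra $A$ is $KK_X$-equivalent to a unital continuous $C(X)$-algebra whose fibers are Kirchberg algebras. These fibers are $KK$-contractible, hence isomorphic to $\OO_2$ \cite{Ror}.
\end{proof}

By compactness, for each thin set $Y$ there are a finite open cover $(U_i)$ of $X$ and round open discs $D_i\subset S^2$ with pairwise disjoint closures such that
\begin{equation}\label{eq:normal}
Y\subset (X\times S^2)\setminus\bigcup\nolimits_iU_i\times D_i .
\end{equation}
The right hand side is again thin.

We also need Kirchberg's classification theorem \cite{Kir,Gabe} in the following form. Let $A$ and $B$ be nuclear $\OO_\infty$-stable continuous $C(X)$-algebras with nonzero simple fibers, and let $\sigma\in KK_X(A,B)$ be invertible. Then $\sigma$ lifts to a $C(X)$-linear isomorphism if both algebras are stable, or if both are unital and $\sigma_*[1_A]=[1_B]$.

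\begin{proof}[Proof of Theorem~\ref{thm:main}]
The fibers of an invertible element are always invertible, so only the converse is at issue in (i) and (ii).

(iv)$\Rightarrow$(ii). Let $C$ be a cone of $\sigma$ in $E_X$. If all $\sigma_x$ are invertible, then the fibers of $C$ are $E$-contractible by (E1). So are the fibers of each $C(U)$, since they equal $C(x)$ or $0$. By Proposition~\ref{prop:contractible} every $C(U)$ is $E$-contractible, and $\sigma$ is invertible by (E2).

(ii)$\Rightarrow$(i). This follows from (E3).

(i)$\Rightarrow$(iii). The algebra $A$ is nuclear because its fibers are \cite{Blan}. The zero element of $KK_X(A\ot\OO_\infty,C(X)\ot\OO_2)$ is fiberwise invertible, hence invertible. Now apply Kirchberg's theorem.

(iii)$\Rightarrow$(iv). Suppose that (K) fails for the thin sets $Y_k$. It still fails if we replace them by larger thin sets, which we choose as follows. Take $U_i$ and $D_i$ as in \eqref{eq:normal} for $Y_k$, and let $w_i$ be the center of $D_i$. Let $\rho_i\ge0$ be a continuous function on $X$, bounded by the radius of $D_i$ and positive exactly on $U_i$. Replace $Y_k$ by
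\[
\{(x,z): d(z,w_i)\ge\rho_i(x)\text{ for all }i\}.
\]
This set is thin, and its projection onto $X$ is open because the radii of the deleted discs vary continuously. So $Y=\varprojlim Y^{(n)}\to X$ is an open surjection.

Each $b_k$ vanishes on each $Y_x$, since $z_k:Y_x\to S^2$ is not onto. If $b_1\cdots b_n$ vanished on $Y$, it would vanish on some $Y^{(m)}$ with $m\ge n$, and so would $b_1\cdots b_m$. Thus Proposition~\ref{prop:bundle} applies, and it contradicts (iii).
\end{proof}

The last part of the proof shows that every space without property (K) carries an $\OO_2$-bundle with nonzero $K_0$-group. This gives the final assertion of Theorem~\ref{thm:negative}.

\section{$C$-spaces and cohomological dimension}\label{sec:dim}

For a compact metrizable space $Z$ and a CW complex $L$, write $Z\,\tau\,L$ if every map from a closed subset of $Z$ to $L$ extends over $Z$. This property passes to closed subsets and to finite unions of closed subsets. Recall that $\dim_\ZZ X\le2$ is equivalent to $X\,\tau\,\CP^\infty$. The next lemma is known in extension theory; we include a proof. Put $I=[0,1]$.

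\begin{lemma}\label{lem:susp}
If $Z\,\tau\,L$, then $(Z\times I)\,\tau\,\Sigma L$.
\end{lemma}
\begin{proof}
Regard $\Sigma L$ as a union of two cones, with height function $\Sigma L\to[-1,1]$. Let $C\subset Z\times I$ be closed and let $g:C\to\Sigma L$ be a map. Let $C_\pm$ be the set where $\pm\,\mathrm{height}(g)\ge1/2$. Choose $u_0:Z\times I\to[-1,1]$ equal to $\pm1$ on $C_\pm$. Choose a subdivision $(t_j)$ of $I$ such that $u_0(z,\cdot)$ varies by less than $1/4$ on each subinterval, for all $z$. Put $u(z,t_j)=u_0(z,t_j)+(-1)^j/2$ and interpolate linearly in $t$.

Then $\pm u>0$ on $C_\pm$, and $u(z,\cdot)$ has nonzero slope on each subinterval. So $N=u^{-1}(0)$ is a finite union of closed sets which embed in $Z$, and $N\,\tau\,L$. By deforming the height of $g$, we may assume that it has the same sign as $u$ on $C$. Extend $g|_{C\cap N}$ to a map $N\to L$. Then extend over $\{u\ge0\}$ and $\{u\le0\}$ with values in the two contractible cones. The homotopy extension theorem gives an extension of the original map.
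\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $Y_1,Y_2,\dots$ be thin. We may assume that each $Y_k$ equals the right hand side of \eqref{eq:normal} for a finite open cover $\mathcal U_k$.

(a) By the definition of a $C$-space and compactness, $X=F_1\cup\dots\cup F_n$, where $F_k$ is a finite disjoint union of closed sets, each contained in a member of $\mathcal U_k$. Over each of these sets the coordinate $z_k$ misses a point of $S^2$. So $b_k$ lifts to $K^0(Y^{(n)},Y^{(n)}|_{F_k})$, and $b_1\cdots b_n$ lifts to $K^0(Y^{(n)},Y^{(n)})=0$.

(b) Consider the cohomology theory
\[
h^m(Z,C)=\varinjlim_j\,[\Sigma^j(Z/C),\Sigma^{j+m}\CP^\infty]
\]
on compact metrizable pairs. It depends only on $Z\setminus C$, and we denote it by $h^m_c(Z\setminus C)$. We claim that $h^m_c(V)=0$ for all locally closed $V\subset X$ and all $m\ge1$. Indeed, to contract a representative at stage $j$ one has to extend a map from a closed subset of $X\times I^{j+1}$ to $\Sigma^{j+m}\CP^\infty$. This is possible, since $(X\times I^{j+m})\,\tau\,\Sigma^{j+m}\CP^\infty$ by Lemma~\ref{lem:susp}.

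The covers $\mathcal U_1,\mathcal U_2,\mathcal U_3$ define a finite filtration of $X$ by closed sets such that over each stratum $V$ the space $Y^{(3)}$ is a product $V\times\Gamma$. Here $\Gamma$ is a product of three spheres with holes, so it is homotopy equivalent to a finite complex of dimension at most $3$. The claim and an induction over the cells give $h_c^4(V\times\Gamma)=0$. Hence $h^4(Y^{(3)})=0$, and the map
\[
Y^{(3)}\to S^2\times S^2\times S^2\to \Sigma^4S^2\subset\Sigma^4\CP^\infty
\]
is stably null-homotopic. The Bott class of $S^2=\CP^1$ extends over $\CP^\infty$, so $b_1b_2b_3$ is the pullback of a reduced class by this map. Therefore $b_1b_2b_3=0$.
\end{proof}

Recall the Edwards--Walsh theorem \cite{Wal}: if $\dim_\ZZ X\le n$, there is a cell-like map $\pi:Z\to X$ from a compact metrizable space with $\dim Z\le n$. Cell-like means that all the fibers $Z_x$ have trivial shape.

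\begin{proof}[Proof of Theorem~\ref{thm:negative}{\rm (a)}]
Dranishnikov \cite{Dra} (see also \cite{DraS}) constructed a compactum $X$ with $\dim_\ZZ X=3$ and a map $g$ from $X$ to a sphere of dimension at least $4$ which is nonzero on reduced K-theory with $\ZZ/p$ coefficients, for a prime $p$. Let $\pi:Z\to X$ be cell-like with $\dim Z\le3$. The fibers $\CC\to C(Z_x)$ of $\pi^*:C(X)\to C(Z)$ are $E$-equivalences by the UCT. If $X$ had property (K), then $\pi^*$ would be an $E$-equivalence by Theorem~\ref{thm:main}. This is impossible, because $g\pi$ is null-homotopic.
\end{proof}

\begin{remark}\label{rem:DW}
Let $X$ be a compactum with $\dim_\ZZ X=2$ and $\dim X=\infty$ \cite{DW}. It is not a $C$-space, since $\dim=\dim_\ZZ$ for compact $C$-spaces \cite{Anc,DraS}. It is not hypercomplete either. To see this, let $\pi:Z\to X$ be cell-like with $\dim Z\le2$. By proper base change \cite[Sec.~7.3]{Lur}, the map $F\to\pi_*\pi^*F$ is an equivalence on stalks for every sheaf of spaces $F$. If it were always an equivalence, then $[C,S^2]\to[\pi^{-1}C,S^2]$ would be bijective for every closed $C\subset X$. Then $Z\,\tau\,S^2$ would imply $X\,\tau\,S^2$, that is, $\dim X\le 2$.
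\end{remark}

\section{A weakly infinite dimensional base}\label{sec:wid}

We start from a product $W=\prod_k\RP^{m_k}$ and blow it up infinitely often, so that every sequence of pairs of closed sets becomes inessential. The difficulty is to keep the products of the canonical K-theory classes nonzero. Inverse limit constructions of this kind, and the use of the Sullivan conjecture in them, go back to \cite{Dra,DW}. Steenrod squares were used in a related way in \cite{BO} to obstruct classes from being Gysin images.

In this section $H^*$ is \v Cech cohomology with $\ZZ/2$ coefficients, and modules are unstable modules over the mod $2$ Steenrod algebra. For a module $M$, let $D_nM$ be the submodule generated by all $\Sq^ju$ with $j\ge0$ and $j>\deg u-n$. It is the smallest submodule such that $M/D_nM$ is the $n$-fold suspension of an unstable module. The functor $D_n$ preserves injections and surjections. A \emph{word} is a composite $\Delta=D_{l_1}\cdots D_{l_r}$, so that $\Delta M\subset M$. Words have the following two properties.
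\begin{enumerate}
\item[(W1)] If $M'\to M\to M''$ is exact, $\Delta'M'=0$ and $\Delta''M''=0$, then $\Delta'\Delta''M=0$.
\item[(W2)] Inserting letters $D_n$ into a word $\Delta$ does not change $\Delta M$ in degrees less than $n$.
\end{enumerate}
For (W1), note that $\Delta''M$ lies in the image of $M'$. For (W2), note that $D_nM$ and $M$ agree in degrees less than $n$, and that Steenrod operations do not lower degrees.

Define words recursively by $\Delta_\emptyset=\id$ and
\[
\Delta_{n_1,\dots,n_k}=\Delta'\Delta'\Delta'D_{n_1}\Delta',\qquad\text{where }\Delta'=\Delta_{n_2,\dots,n_k}.
\]
Then $\Delta_{n_1,\dots,n_{k+1}}$ arises from $\Delta_{n_1,\dots,n_k}$ by inserting letters $D_{n_{k+1}}$.

For a proper map $p:Z'\to Z$ of separable locally compact metrizable spaces, let $H^*(p)$ be the compactly supported cohomology of the open mapping cylinder $Z\cup_p(Z'\times[0,1))$. If $Z$ is compact, this is the reduced cohomology of the mapping cone. For a closed set $C\subset Z$ and a proper map $q:Z''\to Z'$, there are exact sequences of modules
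\begin{equation}\label{eq:exact}
H^*(p|_{Z\setminus C})\to H^*(p)\to H^*(p|_C),\qquad H^*(p)\to H^*(pq)\to H^*(q),
\end{equation}
where $p|_C$ denotes the part of $p$ over $C$.

The \emph{blow-up} of $Z$ along a map $F:Z\to\RR^n$ is the projection
\[
p:\{(z,v)\in Z\times S^{n-1}:F(z)=|F(z)|v\}\to Z.
\]
Its \emph{center} is $C=F^{-1}(0)$. It is a homeomorphism off $C$, and over $C$ its open mapping cylinder is $C\times\RR^n$. Hence $H^*(p)\cong\Sigma^nH_c^*(C)$ and $D_nH^*(p)=0$.

Fix integers $n_1,\dots,n_k$. A finite sequence of blow-ups $Z_t\to\dots\to Z_0$ is \emph{admissible} if its steps are given colors in $\{1,\dots,k\}$ in such a way that:
\begin{itemize}
\item a step of color $c$ is a blow-up along a map to $\RR^{n_c}$;
\item if the color $c$ occurs, there is a continuous real function $f_c$ on the base of the first step of color $c$ such that the centers of the steps of color $c$ lie over pairwise distinct level sets of $f_c$.
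\end{itemize}
The point of the next lemma is that the word does not depend on $t$.

\begin{lemma}\label{lem:colors}
The composite $p$ of an admissible sequence satisfies $\Delta_{n_1,\dots,n_k}H^*(p)=0$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Admissibility is preserved if we pass to consecutive steps, restrict over a locally closed subset of the base, or omit steps with empty center. Put $\Delta'=\Delta_{n_2,\dots,n_k}$. We may assume that the color $1$ occurs. Write $p=p'q$, where $q:Z_t\to Z_s$ and $Z_s$ is the base of the first step of color $1$. By induction, $\Delta'H^*(p')=0$.

Let $C\subset Z_s$ be the union of the finitely many level sets of $f_1$ which carry the centers of color $1$. Over $Z_s\setminus C$ these centers are empty, so $\Delta'H^*(q|_{Z_s\setminus C})=0$. Over each of the level sets, $q$ consists of steps of colors greater than $1$, then one step of color $1$, then further steps of colors greater than $1$. By \eqref{eq:exact} and (W1), $\Delta'D_{n_1}\Delta'H^*(q|_C)=0$. Two more applications of \eqref{eq:exact} and (W1) finish the proof.
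\end{proof}

We now relate words to K-theory. A space of CW homotopy type is \emph{$2$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of them finite $2$-groups. A \emph{$\Delta$-tower} over a $2$-finite space $Y_0$ is a finite sequence $Y_r\to\dots\to Y_0$ in which $Y_{i+1}$ is the homotopy fiber of a map $Y_i\to K(\ZZ/2,d_i)$ which represents a class in $\Delta H^{>0}(Y_i)$. All the $Y_i$ are then $2$-finite. Liftings are understood up to homotopy, and mapping spaces are replaced by CW approximations.

Put $B=\RP^\infty$. We use the following properties of Lannes' functor $T$ on unstable modules \cite{Lan,Mor}. It is exact, it commutes with direct limits and with suspension, and it fixes modules concentrated in degree $0$. For $2$-finite $Y$ there is a natural isomorphism $TH^*(Y)\cong H^*(\Map(B,Y))$.

\begin{lemma}\label{lem:lannes}
Let $Y$ be $2$-finite, let $Y_r\to Y_0$ be a $\Delta$-tower, and let $g:\Map(B,Y)\to Y_0$ be a map. There is a $\Delta$-tower $Y'\to Y$ such that the composite $\Map(B,Y')\to Y_0$ lifts to $Y_r$.
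\end{lemma}
\begin{proof}
By induction it suffices to treat $r=1$. For every module $M$, the quotient $TM/TD_nM=T(M/D_nM)$ is an $n$-fold suspension. So $D_nTM\subset TD_nM$, and therefore $\Delta TM\subset T\Delta M$.

Take $M=H^{>0}(Y)$. Since $TH^*(Y)=H^0(Y)\oplus TM$, we have $H^{>0}(\Map(B,Y))\subset TM$. Thus $g$ pulls the class which defines $Y_1$ back to an element $u\in\Delta TM\subset T\Delta M$. It follows that $u\in TM_0$ for a finitely generated submodule $M_0\subset\Delta M$. Killing homogeneous generators of $M_0$ one after the other, we obtain a $\Delta$-tower $Y'\to Y$ such that $M_0\to H^*(Y')$ is zero. Then $u$ vanishes on $\Map(B,Y')$.
\end{proof}

Let $\KM=\Omega^\infty(KU/2)$ be the space which represents $K^0(-;\ZZ/2)$. Its homotopy groups are $\ZZ/2$ in even degrees and $0$ in odd degrees, so its Postnikov sections $\KM_d$ are $2$-finite. Let $P$ be a finite complex. A class $y:P\to\KM$ is \emph{$\Delta$-essential} if there are a map $g:\KM\to Y_0$ to a $2$-finite space and a $\Delta$-tower $Y_r\to Y_0$ such that $gy$ does not lift to $Y_r$.

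Let $\xi$ be the class of the complexified tautological line bundle on $\RP^\infty$ minus $1$. We use the same letter for its restrictions. On $\RP^2$ it is the pullback of $b$ by the collapse map $\RP^2\to S^2$.

\begin{lemma}\label{lem:step}
If $y\in K^0(P;\ZZ/2)$ is $\Delta$-essential, then $y\times\xi\in K^0(P\times\RP^m;\ZZ/2)$ is $\Delta$-essential for all large $m$.
\end{lemma}
\begin{proof}
Multiplication by $2$ is null on $KU/2$. The cofibration $\RP^2\to S^2\xrightarrow{2}S^2$ and Bott periodicity therefore show that multiplication by $\xi$ is a split injection from $KU/2$ to the function spectrum $F(\RP^2_+,KU/2)$. So there is a map $\rho:\Map(\RP^2,\KM)\to\KM$ which carries the adjoint of $y\times\xi$ to $y$.

Let $g$ and $Y_r\to Y_0$ witness that $y$ is essential. As $Y_0$ has only finitely many nonzero homotopy groups, $g\rho$ factors through $\Map(\RP^2,Y)$, where $Y=\KM_d$ and $d$ is large. Composing with restriction to $\RP^2$, we get a map $\Map(B,Y)\to Y_0$. Let $Y'\to Y$ be given by Lemma~\ref{lem:lannes}. If the map $P\times B\to Y$ defined by $y\times\xi$ lifted to $Y'$, then its adjoint $P\to\Map(B,Y')$ would give a lifting of $gy$ to $Y_r$. So it does not lift. For large $m$, restriction from $P\times B$ to $P\times\RP^m$ is bijective on homotopy classes of maps to $Y$ and to $Y'$. Hence there is no lifting on $P\times\RP^m$ either.
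\end{proof}

\begin{proposition}\label{prop:numbers}
There are integers $m_k,n_k\ge2$ such that, for every $k$, the mod $2$ reduction $y_k$ of $\xi\times\dots\times\xi$ on $W_k=\RP^{m_1}\times\dots\times\RP^{m_k}$ is $\Delta_{n_1,\dots,n_k}$-essential.
\end{proposition}
\begin{proof}
Take $m_1=2$ and $n_1=3$. The base component of $\KM$ is simply connected, and $y_1$ is the collapse $\RP^2\to S^2$ followed by the generator of $\pi_2(\KM)=\ZZ/2$. So there is a map $g:\KM\to K(\ZZ/2,2)$ such that $gy_1$ is not null-homotopic. Since $*\to K(\ZZ/2,2)$ is a $D_3$-tower, $y_1$ is $D_3$-essential.

Given a tower which witnesses the assertion for $k$, choose $n_{k+1}\geq2$ larger than all its degrees $d_i$. By (W2) it is also a $\Delta_{n_1,\dots,n_{k+1}}$-tower. Now choose $m_{k+1}$ by Lemma~\ref{lem:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negative}{\rm (b)}]
Take $m_k$ and $n_k$ from Proposition~\ref{prop:numbers} and put $Z_0=W=\prod_k\RP^{m_k}$. We construct blow-ups $Z_{t+1}\to Z_t$ inductively. Fix a bijection $c\mapsto(s(c),i(c))$ from $\mathbb N$ onto $\{0,1,\dots\}\times\mathbb N$. Once $Z_s$ is constructed, choose a dense sequence in $C(Z_s,\RR)$. Let $f_c$ be the $i(c)$-th term of the sequence chosen for $Z_{s(c)}$; we regard it also as a function on all later stages.

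A \emph{task} is a tuple $(c,j_2,\dots,j_{n_c})$ of positive integers. Enumerate the tasks in advance. At time $t$, take the first task not yet performed all of whose functions are defined on $Z_t$. Let $Z_{t+1}$ be the blow-up of $Z_t$ along
\[
F=\Big(f_c-\tfrac1{t+2},\,f_{j_2},\dots,f_{j_{n_c}}\Big),
\]
and give this step the color $c$. Every task is eventually performed, and every finite part of the sequence is admissible. Put $X=\varprojlim Z_t$. The functions $f_c$ are dense in $C(X,\RR)$.

\emph{The space $X$ is weakly infinite dimensional.} Let $(A_i,B_i)$, $i\ge1$, be pairs of disjoint closed sets. Choose $j_i$ such that $f_{j_i}<-1$ on $A_i$ and $f_{j_i}>1$ on $B_i$. Put $n=n_{j_1}$. The task $(j_1,\dots,j_n)$ produces a map $v:X\to S^{n-1}$ with $F=|F|v$. Its coordinate $v_i$ is negative on $A_i$ and positive on $B_i$. So the sets $v_i^{-1}(0)$, $i\le n$, are partitions between $A_i$ and $B_i$, and they have no common point.

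\emph{The space $X$ does not have property {\rm (K)}.} Let $\xi_k$ be the pullback of $\xi$ from the $k$-th factor of $W$. It vanishes at each point of $X$. By Proposition~\ref{prop:bundle} with $Y=X$, and Theorem~\ref{thm:main}, it suffices to show that $\xi_1\cdots\xi_k\ne0$ in $K^0(X)$ for all $k$.

Suppose not. Then $\xi_1\cdots\xi_k$ vanishes on some $Z_t$. After increasing $k$, we may assume that all the colors which occur in $p:Z_t\to W$ are at most $k$. The mod $2$ reduction of $\xi_1\cdots\xi_k$ extends from $W$ to a map $y:C\to\KM$ on the mapping cone $C$ of $p$. By Lemma~\ref{lem:colors}, $\Delta H^{>0}(C)=0$ for $\Delta=\Delta_{n_1,\dots,n_k}$. Consequently every map from $C$ to a $2$-finite space lifts, one step at a time, through every $\Delta$-tower. The restriction of $y$ to a slice $W_k\subset W$ is $y_k$. So $y_k$ is not $\Delta$-essential, contrary to Proposition~\ref{prop:numbers}.
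\end{proof}

\section{The Universal Coefficient Theorem}

Let $\mathcal B$ be the class of C*-algebras $B$ such that $E_*(B,D)=0$ whenever $K_*(D)=0$. It contains the commutative algebras and is closed under cones and countable direct sums. A nuclear algebra belongs to $\mathcal B$ if and only if it satisfies the UCT \cite[Thm.~23.10.5]{BlaK}. A member of $\mathcal B$ with zero K-theory is $E$-contractible.

\begin{proof}[Proof of Theorem~\ref{thm:uct}]
Let $N$ be any $C(X)$-algebra. For an open set $U$, a class $\eta\in K_*(N/N(X\setminus\overline U))$ defines an element of $E_{X,*}(C_0(U),N)$, namely $\id_{C_0(U)}\ot\eta$ followed by multiplication. Its fiber at $x\in U$ is the image of $\eta$ in $K_*(N(x))$. Let $U$ run through a countable base and $\eta$ through all such classes. By continuity of K-theory, we obtain a morphism $P\to N$ in $E_X$ which is surjective on the K-theory of every fiber. Here $P$ is a commutative $C(X)$-algebra.

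Let $A$ be as in the theorem. Starting from $N_0=A$, form exact triangles $P_j\to N_j\to N_{j+1}$ in this way, and let $N_\infty$ be the homotopy colimit of the $N_j$. The maps $K_*(N_j(x))\to K_*(N_{j+1}(x))$ are zero, so $K_*(N_\infty(x))=0$. Moreover $N_\infty(x)\in\mathcal B$, because $A(x)$ and all the $P_j(x)$ belong to $\mathcal B$. Thus the fibers of $N_\infty$ are $E$-contractible. By Proposition~\ref{prop:contractible}, so is $N_\infty$.

If $K_*(D)=0$, then $E_*(P_j,D)=0$, so each map $E_*(N_{j+1},D)\to E_*(N_j,D)$ is bijective. The Milnor sequence gives $E_*(A,D)\cong E_*(N_\infty,D)=0$. Hence $A\in\mathcal B$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AG} D.~F. Addis and J.~H. Gresham, A class of infinite-dimensional spaces. Part I, \emph{Fund. Math.} 101 (1978), 195--205.
\bibitem{Anc} F.~D. Ancel, The role of countable dimensionality in the theory of cell-like relations, \emph{Trans. Amer. Math. Soc.} 287 (1985), 1--40.
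\bibitem{BO} O.~Benoist and J.~C. Ottem, Two coniveau filtrations, \emph{Duke Math. J.} 170 (2021), 2719--2753.
\bibitem{BlaS} B.~Blackadar, Shape theory for C*-algebras, \emph{Math. Scand.} 56 (1985), 249--275.
\bibitem{BlaK} B.~Blackadar, \emph{K-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.
\bibitem{Blan} \'E.~Blanchard, D\'eformations de C*-alg\`ebres de Hopf, \emph{Bull. Soc. Math. France} 124 (1996), 141--215.
\bibitem{Bun} U.~Bunke, $E$-theory of $X$-$C^*$-algebras and functor formalisms, arXiv:2605.19863.
\bibitem{BD} U.~Bunke and B.~D\"unzinger, $E$-theory is compactly assembled, arXiv:2402.18228.
\bibitem{Cun} J.~Cuntz, K-theory for certain C*-algebras, \emph{Ann. of Math.} 113 (1981), 181--197.
\bibitem{Dad} M.~Dadarlat, Fiberwise $KK$-equivalence of continuous fields of C*-algebras, \emph{J. K-Theory} 3 (2009), 205--219; arXiv:math/0611408.
\bibitem{DM} M.~Dadarlat and R.~Meyer, E-theory for C*-algebras over topological spaces, \emph{J. Funct. Anal.} 263 (2012), 216--247.
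\bibitem{Dra} A.~N. Dranishnikov, On a problem of P.~S. Aleksandrov, \emph{Math. USSR-Sb.} 63 (1989), 539--545.
\bibitem{DraS} A.~N. Dranishnikov, Cohomological dimension theory of compact metric spaces, arXiv:math/0501523.
\bibitem{DW} J.~Dydak and J.~J. Walsh, Infinite dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture, \emph{Topology} 32 (1993), 93--104.
\bibitem{Fed} V.~V. Fedorchuk, Weakly infinite-dimensional spaces, \emph{Russian Math. Surveys} 62 (2007), 323--374.
\bibitem{Gabe} J.~Gabe, Classification of $\OO_\infty$-stable C*-algebras, \emph{Mem. Amer. Math. Soc.} 293 (2024).
\bibitem{GHT} E.~Guentner, N.~Higson and J.~Trout, Equivariant E-theory for C*-algebras, \emph{Mem. Amer. Math. Soc.} 148 (2000), no.~703.
\bibitem{HRW} I.~Hirshberg, M.~R{\o}rdam and W.~Winter, $C_0(X)$-algebras, stability and strongly self-absorbing C*-algebras, \emph{Math. Ann.} 339 (2007), 695--732.
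\bibitem{Kas} G.~G. Kasparov, Equivariant KK-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988), 147--201.
\bibitem{Kir} E.~Kirchberg, Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren, in \emph{C*-algebras (M\"unster, 1999)}, Springer, 2000, 92--141.
\bibitem{Lan} J.~Lannes, Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire, \emph{Publ. Math. IH\'ES} 75 (1992), 135--244.
\bibitem{Lur} J.~Lurie, \emph{Higher topos theory}, Princeton Univ. Press, 2009.
\bibitem{Mor} F.~Morel, Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$, \emph{Bull. Soc. Math. France} 124 (1996), 347--373.
\bibitem{PT} E.~Park and J.~Trout, Representable E-theory for $C_0(X)$-algebras, \emph{J. Funct. Anal.} 177 (2000), 178--202.
\bibitem{Ror} M.~R{\o}rdam, \emph{Classification of nuclear, simple C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.
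\bibitem{Wal} J.~J. Walsh, Dimension, cohomological dimension, and cell-like mappings, Lecture Notes in Math. 870, Springer, 1981, 105--118.
\end{thebibliography}

\end{document}
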